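\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,hyperref}
\usepackage[all,cmtip]{xy}

\DeclareMathOperator{\hocolim}{hocolim}
\DeclareMathOperator{\pd}{pd}
\def\D{\mathbb D}
\def\T{\mathcal T}
\def\A{\mathcal A}
\def\F{\mathcal F}
\def\M{\mathcal M}
\def\W{\mathcal W}
\def\Pj{\mathcal P}
\def\Z{\mathbb Z}
\def\sX{\mathscr X}
\def\sY{\mathscr Y}
\def\sE{\mathscr E}
\def\Dp{\mathbf D_{\mathrm{per}}}
\def\Kp{\mathbf K_{\mathrm{per}}}
\def\Dif{\mathrm{Dif}}
\def\dia{\mathrm{dia}}
\def\real{\mathrm{real}}
\def\Tot{\mathrm{Tot}}
\def\Ho{\mathrm{Ho}}
\def\Mod{\mathrm{Mod}}
\def\Sp{\mathrm{Sp}}
\def\id{\mathrm{id}}
\def\op{{\mathrm{op}}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title[Periodic Morita theory]{Periodic Morita theory and the exactness of Franke's functor}
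\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct exact realization functors on periodic derived categories. Let $\T$ be the base of a strong stable derivator and let $H\colon\T\to\A$ be a conservative homology theory along which projectives (or injectives) lift. If $\A$ has a splitting of order $N$ and global dimension $d<N$, we obtain an equivalence of triangulated categories
\[
\real\colon\Dp(\A)\to\T.
\]
This is the triangulated form of Franke's algebraicity conjecture, which was known for stable $\infty$-categories when $d\leq N-3$. The bound $d<N$ is optimal for every $N\geq2$. As consequences, the homotopy category of $KU$-modules and the bootstrap category of $C^*$-algebras are algebraic triangulated categories, and the $K_{(p)}$-local stable homotopy category is rigid only for $p=2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
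\tableofcontents

\section*{Introduction}

{\bf Exotic equivalences} are equivalences of homotopy categories that do not come from an equivalence of models. Their study began with Bousfield's algebraic classification of $K$-local spectra at an odd prime \cite{Bo}. Franke \cite{Fr} proposed a general explanation: if a homology theory takes values in an Abelian category whose global dimension $d$ is smaller than its sparseness $N$, then the homotopy category should be a derived category of periodic complexes. He constructed a comparison functor, but Patchkoria \cite{Pa12} found a gap in the proof that it is an equivalence, and the statement became known as {\bf Franke's algebraicity conjecture}. After results in small dimension \cite{Pa12,Pa17b} and for $E(n)$-local spectra at large primes \cite{Ps}, Patchkoria and Pstr\k{a}gowski \cite{PP} proved that, for a stable $\infty$-category, there is an equivalence of homotopy $(N-d)$-categories.

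\smallskip
A separate problem is whether the two categories are equivalent as {\bf triangulated categories}. This is what matters for questions of rigidity, and for deciding whether a triangulated category is algebraic. Patchkoria gave a positive answer for modules over $KU_{(p)}$ with $p$ odd \cite{Pa17a}, and for $E(1)$-local spectra with $p\geq5$ \cite{Pa17b}. The equivalence of \cite{PP} is shown there to be exact when $N-d\geq3$. These results leave out the two oldest examples: modules over $KU$ itself, where $N-d=1$, and $E(1)$-local spectra at $p=3$, where $N-d=2$. When $N-d=2$ one can approach exactness by combining \cite{PP} with the description of triangles by Toda brackets (see \cite{He,BM}). When $N-d=1$ the theorem of \cite{PP} compares only the underlying categories, and to our knowledge the problem was open even for $KU$. We solve it for all $d<N$.

\smallskip
Our method comes from the theory of {\bf realization functors} for $t$-structures \cite{BBD,Be}, in the form given to it by Virili \cite{Vi}. Working in a stable derivator, he identifies complexes over a heart with coherent filtered diagrams, which are singled out by conditions on the \emph{cones} of their structure maps. Short exact sequences of complexes thereby become triangles of diagrams. The homotopy colimit is then exact by construction, and equivalences are obtained by d\'evissage. A periodic category has no bounded $t$-structure, but we show that this plan can still be carried out, with the filtration wound around a circle.

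\bigskip\noindent
{\bf General setting.}
Let $\D$ be a strong stable derivator defined on finite posets, and let $\T$ be its base. Every stable model category and every stable $\infty$-category gives an example. Let $\A$ be an Abelian category with an autoequivalence $[1]$. A {\bf homology theory} is a homological functor $H\colon\T\to\A$ with a natural isomorphism $H\Sigma\cong[1]H$. It is {\bf conservative} if it reflects isomorphisms. A {\bf splitting of order $N$} is a product decomposition
\[
\A=\prod_{i\in\Z/N}\A_i\qquad\text{with}\qquad\A_i[1]=\A_{i+1}.
\]
We always assume $N\geq2$. We say that {\bf projectives lift} if $\A$ has enough projectives, and each of them is isomorphic to $HP$ for some $P\in\T$ such that $H\colon\T(P,X)\to\A(HP,HX)$ is bijective for all $X$. The condition that {\bf injectives lift} is dual.

A {\bf differential object} is an object $C\in\A$ with a map $\partial\colon C\to C[1]$ such that $\partial[1]\circ\partial=0$. We write $hC$ for its homology, and $\Dp(\A)$ for the derived category of differential objects.

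\bigskip\noindent
{\bf Main results.}
The realization functor exists as soon as a single negative extension group vanishes.

\medskip\noindent
{\bf Theorem A} (Theorem \ref{thm_real}){\bf.}
{\em Let $H\colon\T\to\A$ be a conservative homology theory, where $\A$ has a splitting of order $N$. Let $\F\subseteq\A$ be closed under subobjects, finite sums and shifts, and let $\M_i:=H^{-1}(\F\cap\A_i)$. Suppose that $H\colon\M_i\to\F\cap\A_i$ is an equivalence and that $\T(\Sigma\M_i,\M_i)=0$, for all $i$. Then there is a functor $\real$ from differential objects in $\F$ to $\T$, with $H\circ\real\cong h$, that sends short exact sequences to triangles with natural connecting maps.}

\medskip
D\'evissage now gives our main result.

\medskip\noindent
{\bf Theorem B} (Theorems \ref{thm_main} and \ref{thm_sharp}){\bf.}
{\em Let $H\colon\T\to\A$ be a conservative homology theory along which projectives or injectives lift. If $\A$ has a splitting of order $N$ and global dimension $d<N$, there is an equivalence of triangulated categories
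\[
\real\colon\Dp(\A)\to\T
\]
such that $H\circ\real\cong h$. For each $N\geq2$ there is an example with $d=N$ in which the two categories are not even equivalent as categories.}

\medskip
The proof is independent of \cite{PP} and needs no model for $\D$. It also applies to diagram categories of small dimension (Corollary \ref{cor_diagrams}). We do not reprove the statement of \cite{PP} on higher homotopy categories, nor do we compare our functor with theirs.

\medskip\noindent
{\bf Theorem C} (Corollaries \ref{cor_modules} and \ref{cor_boot}){\bf.}
{\em The homotopy category of $R$-modules is triangle equivalent to the derived category of $\pi_*R$ for $R=KU$, $ko[1/2]$ and $\mathit{tmf}[1/6]$. The bootstrap category of separable $C^*$-algebras is triangle equivalent to the derived category of $2$-periodic complexes of countable Abelian groups.}

\medskip\noindent
{\bf Theorem D} (Corollary \ref{cor_chromatic}){\bf.}
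{\em If $n\geq1$ and $2p-2>n^2+n$, the triangulated category of $E(n)$-local spectra at $p$ has an exotic algebraic model. This includes $(n,p)=(1,3)$ and $(2,5)$.}

\medskip
Let us indicate what is new in the construction. Franke encodes a differential object by a crown-shaped diagram whose vertices realize its boundaries $B$ and its cycles $Z$. Neither $B$ nor $Z$ is an exact functor, so the cone of a map of such crowns is usually not of the same kind. Following \cite{Vi}, we replace the condition on the upper vertices by a condition on cones. This allows us to use any subobject $B\subseteq W\subseteq Z$ in place of $B$, and along a short exact sequence the subobjects $W$ can be chosen to form an exact sequence too. Morphisms need not lift uniquely to these more general crowns. The main step, Proposition \ref{prop_section}, chooses the lifts functorially, by a Kan extension from a subdivided crown.

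\section{Preliminaries on derivators and differential objects}

\subsection{Stable derivators}
Our reference for derivators is \cite{Gr}. Let $\D$ be a strong stable derivator on finite posets, with base $\T$. We use the following standard facts.
\begin{itemize}
\item Each $\D(I)$ is triangulated, and the underlying diagram functor $\dia\colon\D(I)\to\T^I$ reflects isomorphisms.
\item A map $u\colon I\to J$ gives an adjunction of exact functors $(u_!,u^*)$, and $(u_!\sY)_y$ is the homotopy colimit of $\sY$ over $\{x:u(x)\leq y\}$.
\item For $s\leq t$ in $I$, the cone of $\sY_s\to\sY_t$ is an exact functor of $\sY\in\D(I)$, and the associated triangle is natural in $\sY$.
\item The opposite of $\D$ and the shifted derivators $\D^I=\D(I\times-)$ are strong and stable.
\end{itemize}
For $x\in I$ and $M\in\T$, the diagram $x_!M$ is constant with value $M$ on $\{y:y\geq x\}$ and vanishes elsewhere.

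Call a finite poset {\bf free} if any two comparable elements are joined by exactly one directed path in its Hasse quiver. The next lemma is well known. Its analogue for $\mathbb N$ is the basic lifting tool in \cite{Vi}.

\begin{lem}\label{lem_free}
Let $I$ be free. Then $\dia\colon\D(I)\to\T^I$ is full and essentially surjective, and each $\sX\in\D(I)$ lies in a triangle
\begin{equation}\label{eq_pres}
\bigoplus_{s\to t}t_!\sX_s\overset{\alpha}\longrightarrow\bigoplus_{x\in I}x_!\sX_x\longrightarrow\sX\overset{+}\longrightarrow,
\end{equation}
where the first sum runs over the arrows of the Hasse quiver and the second map consists of the counits. The kernel of $\dia$ on $\D(I)(\sX,\sY)$ is a quotient of $\prod_{s\to t}\T(\Sigma\sX_s,\sY_t)$.
\end{lem}
\begin{proof}
Given $X\in\T^I$, define $\alpha$ on $t_!X_s$ as the difference of the evident maps to $s_!X_s$ and to $t_!X_t$. Let $\widetilde X$ be its cone. Fix $y\in I$. Each $x<y$ is the source of exactly one arrow with target $\leq y$. Hence $\alpha_y$, followed by the projection to $\bigoplus_{x<y}X_x$, is unitriangular. So $\alpha_y$ is a split monomorphism with cokernel $\bigoplus_{x\leq y}X_x\to X_y$, and $\dia\widetilde X\cong X$. Mapping the defining triangle into $\sY$ gives an exact sequence
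\[
\prod_{s\to t}\T(\Sigma X_s,\sY_t)\to\D(I)(\widetilde X,\sY)\to\T^I(X,\dia\sY)\to0.
\]
If $X=\dia\sX$, the identity of $X$ therefore lifts to a map $\widetilde X\to\sX$, which is an isomorphism. All the claims follow.
\end{proof}

\subsection{Periodic derived categories}
For a differential object $C$, let $Z=Z(C)$ be the kernel of $\partial$, and let $B=B(C)\subseteq Z$ be the subobject such that $B[1]$ is the image of $\partial$. Thus $hC=Z/B$.

Let $\F\subseteq\A$ be a full additive subcategory with $\F[1]=\F$, and let $\Dif(\F)$ be the category of differential objects in $\F$. The short exact sequences that split in $\F$ make it a Frobenius category. Its stable category is the homotopy category $\Kp(\F)$, with suspension $(C,\partial)\mapsto(C[1],-\partial[1])$. The category $\Dp(\A)$ is the Verdier quotient of $\Kp(\A)$ by the acyclic objects.

\begin{lem}\label{lem_res}
Suppose that $\A$ has enough projectives and finite global dimension, and that $\F$ contains the subcategory $\Pj$ of projectives. Then the natural functors
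\[
\Kp(\Pj)\to\Kp(\F)/\{\text{acyclic objects}\}\to\Dp(\A)
\]
are equivalences. In particular, $\Dp(\A)$ is algebraic.
\end{lem}
\begin{proof}
We show, by induction on the projective dimension of $C$ in $\A$, that each differential object $C$ receives a quasi-isomorphism from an object of $\Dif(\Pj)$. An epimorphism $P\to C$ in $\A$, with $P$ projective, extends to an epimorphism of differential objects from the contractible object $C_0=P\oplus P[-1]$. If $C$ is not projective, the kernel $C'$ has smaller projective dimension, so there is a quasi-isomorphism $S\to C'$ with $S\in\Dif(\Pj)$. The cone of $S\to C_0$ then maps quasi-isomorphically to $C$.

By the calculus of fractions, it remains to see that an acyclic $C\in\Dif(\Pj)$ is contractible. There is an exact sequence $0\to Z\to C\to Z[1]\to0$. Since $\pd Z=\pd Z[1]$ is finite, $Z$ is projective. So the sequence splits, as required.
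\end{proof}

\section{Lifting differential objects to coherent crowns}\label{sec_crowns}

In this section we single out a class of coherent diagrams and attach to each of them a differential object with two marked subobjects. We show that morphisms lift uniquely when the target is marked minimally. We then use a Kan extension to lift other markings functorially.

\medskip\noindent
{\bf Setting for Sections \ref{sec_crowns} and \ref{sec_real}.}
We fix a conservative homology theory $H\colon\T\to\A$ and a splitting of $\A$ of order $N\geq2$. We write $C_i$ for the component in $\A_i$ of an object $C$. We also fix a full subcategory $\F=\F[1]$ of $\A$ closed under subobjects and finite sums, and let $\M_i:=H^{-1}(\F\cap\A_i)$, so that $\Sigma\M_{i-1}=\M_i$. For all $i\in\Z/N$ we assume:
\begin{enumerate}
\item[(R.1)] $H\colon\M_i\to\F\cap\A_i$ is an equivalence;
\item[(R.2)] $\T(\Sigma X,Y)=0$ for all $X,Y\in\M_i$.
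\end{enumerate}

\subsection{Admissible diagrams}
Let $K$ be the poset with $3N$ elements $b_i,w_i,z_i$, for $i\in\Z/N$, and with Hasse quiver
\[
\xymatrix@R=13pt@C=34pt{
&z_{i-1}&z_i&z_{i+1}&\\
\cdots&w_{i-1}\ar[u]&w_i\ar[u]&w_{i+1}\ar[u]&\cdots\\
&b_{i-1}\ar[u]\ar[uur]&b_i\ar[u]\ar[uur]&b_{i+1}\ar[u]&
}
\]
It is free because $N\geq2$. We write $b_i\sY$, $w_i\sY$ and $z_i\sY$ for the values of $\sY\in\D(K)$. The diagonal arrows define exact functors $c_i\colon\D(K)\to\T$ and natural triangles
\begin{equation}\label{eq_cone}
b_{i-1}\sY\to z_i\sY\to c_i\sY\to\Sigma b_{i-1}\sY.
\end{equation}
The vertical arrows give natural maps $b_i\sY\to w_i\sY\to c_i\sY$, the second of which factors through $z_i\sY$.

\begin{defn}
A diagram $\sY\in\D(K)$ is {\bf admissible} if, for all $i$, the objects $b_i\sY$, $w_i\sY$ and $c_i\sY$ lie in $\M_i$ and both maps
\[
H(b_i\sY)\to H(w_i\sY)\to H(c_i\sY)
\]
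are monomorphisms. A {\bf marked object} $(C,V,W)$ is an object $C\in\Dif(\F)$ with subobjects $B\subseteq V\subseteq W\subseteq Z$. Morphisms of marked objects are maps of differential objects that respect $V$ and $W$.
\end{defn}

For $\sY$ admissible, put
\[
V:=\bigoplus_iH(b_i\sY)\ \subseteq\ W:=\bigoplus_iH(w_i\sY)\ \subseteq\ C:=\bigoplus_iH(c_i\sY).
\]
The last maps in \eqref{eq_cone} induce $\partial\colon C\to V[1]\subseteq C[1]$. This map vanishes on $W$, since $w_i\sY\to c_i\sY$ factors through $z_i\sY$. So $Q\sY:=(C,V,W)$ is a marked object, and $Q$ is an additive functor.

We call an admissible diagram {\bf tight} if $V=B$. In that case $C\to V[1]$ is an epimorphism, and \eqref{eq_cone} shows that
\begin{equation}\label{eq_tight}
z_i\sY\in\M_i\quad\text{and}\quad H(z_i\sY)\to H(c_i\sY)\text{ is the inclusion }Z_i\subseteq C_i.
\end{equation}

\subsection{Unique lifting of morphisms}
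For diagrams with $V=W=B$, the next result is Franke's description of complexes by crowns (see \cite{Fr,Pa12}). We need the source to be an arbitrary admissible diagram.

\begin{prop}\label{prop_lift}
If $\sY$ is admissible and $\sY'$ is tight, the map
\[
Q\colon\D(K)(\sY,\sY')\to\mathrm{Hom}(Q\sY,Q\sY')
\]
is bijective. Moreover, each marked object of the form $(C,B,W)$ is isomorphic to the image under $Q$ of a tight diagram.
\end{prop}
\begin{proof}
We abbreviate $b_i\sY$ to $b_i$ and $b_i\sY'$ to $b_i'$, and similarly for $w,z,c$. Let $u\colon U\to K$ be the inclusion of the two lower rows, a disjoint union of $N$ arrows. Complete the counit to a triangle
\[
u_!u^*\sY\to\sY\overset{\varepsilon}\longrightarrow\sE\overset{+}\longrightarrow.
\]
The diagram $\sE$ vanishes on $U$, so it is the sum of the left Kan extensions of its values $e_i:=z_i\sE$. A map $g\colon\sE\to\sY'$ is therefore a family of maps $g_i\colon e_i\to z_i'$. The $i$-th upper value of $u_!u^*\sY$ is $w_i\oplus b_{i-1}$. Applying the $i$-th cone functor we thus get a triangle
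\begin{equation}\label{eq_e}
w_i\to c_i\overset{q_i}\longrightarrow e_i\to\Sigma w_i,
\end{equation}
and the map $c_i\to c_i'$ induced by $g\varepsilon$ is the composite
\begin{equation}\label{eq_g}
c_i\overset{q_i}\longrightarrow e_i\overset{g_i}\longrightarrow z_i'\to c_i'.
\end{equation}

\noindent$\bullet$ {\bf Injectivity.}
Let $f\colon\sY\to\sY'$ satisfy $Qf=0$. By (R.1), $f$ vanishes at each point of $U$. Since $\T(\Sigma b_i,w_i')=0$ by (R.2), Lemma \ref{lem_free} gives $u^*f=0$. Hence $f=g\varepsilon$ for some $g$. The composite \eqref{eq_g} is zero in homology, so $H(g_iq_i)=0$ by \eqref{eq_tight}. As $c_i,z_i'\in\M_i$, we get $g_iq_i=0$. By \eqref{eq_e}, $g_i$ factors through a map $\Sigma w_i\to z_i'$, which vanishes by (R.2). So $f=0$.

\smallskip\noindent$\bullet$ {\bf Surjectivity.}
Let $\phi\colon(C,V,W)\to(C',B',W')$ be a morphism of marked objects. By (R.1) it gives maps $b_i\to b_i'$, $w_i\to w_i'$ and $c_i\to c_i'$, and these commute with the maps $b_i\to w_i\to c_i\to\Sigma b_{i-1}$, all of which lie in $\M_i$. Choose maps $z_i\to z_i'$ that complete them to morphisms of the triangles \eqref{eq_cone}. The two resulting maps $w_i\to z_i'$ agree after composition with $z_i'\to c_i'$. So they are equal, by \eqref{eq_tight} and (R.1). We have defined a morphism $\dia\sY\to\dia\sY'$. By Lemma \ref{lem_free} it lifts to some $f\colon\sY\to\sY'$.

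The difference $\psi:=\phi-Qf$ vanishes on $W$. Since $B\subseteq W$, we have $\partial'\psi=\psi[1]\partial=0$, so $\psi$ takes values in $Z'$. By \eqref{eq_tight} and (R.1), it is induced by maps $c_i\to z_i'$ that vanish on $w_i$. These are of the form $g_iq_i$, by \eqref{eq_e}. Now \eqref{eq_g} shows that $Q(g\varepsilon)=\psi$, and hence $Q(f+g\varepsilon)=\phi$.

\smallskip\noindent$\bullet$ {\bf Objects.}
Given $(C,B,W)$, use (R.1) to realize $B_i\subseteq W_i\subseteq C_i\to B_{i-1}[1]$ by maps $b_i\to w_i\to c_i\to\Sigma b_{i-1}$ in $\M_i$. Complete the last map to a triangle $b_{i-1}\to z_i\to c_i\to\Sigma b_{i-1}$. The composite $w_i\to\Sigma b_{i-1}$ vanishes by (R.1), so $w_i\to c_i$ lifts to $z_i$. This defines an object of $\T^K$, which lifts to some $\sY\in\D(K)$ by Lemma \ref{lem_free}. The triangles \eqref{eq_cone} of $\sY$ are isomorphic to the chosen ones, by isomorphisms extending the identifications of $b_{i-1}$ and $z_i$. Thus $\sY$ is admissible and $Q\sY\cong(C,B,W)$.
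\end{proof}

Let $\W$ be the category of pairs $(C,W)$ with $C\in\Dif(\F)$ and $B\subseteq W\subseteq Z$. By the proposition, $Q$ identifies the category of tight diagrams with $\W$. We fix a quasi-inverse $L\colon\W\to\D(K)$, so that $QL(C,W)\cong(C,B,W)$ naturally.

\subsection{Totalization}
Consider the exact functor
\[
\Tot:=\hocolim_K\colon\D(K)\to\T.
\]

\begin{lem}\label{lem_tot}
There is a natural isomorphism $H\,\Tot\,L(C,W)\cong hC$.
\end{lem}
\begin{proof}
Let $\sY=L(C,W)$. Applying $\Tot$ to \eqref{eq_pres} gives a triangle
\[
\bigoplus_{s\to t}\sY_s\to\bigoplus_{x\in K}\sY_x\to\Tot\,\sY\overset{+}\longrightarrow.
\]
By \eqref{eq_tight}, the diagonal arrows of $K$ induce maps from objects of $\A_{i-1}$ to objects of $\A_i$, and these are zero. In homology the first map is therefore
\[
B\oplus W\oplus B\to B\oplus W\oplus Z,\qquad(\beta,\omega,\beta')\mapsto(\beta+\beta',\ \omega-\beta,\ -\omega).
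\]
It is a monomorphism, so its cokernel is $H\,\Tot\,\sY$. The summand $Z$ maps onto this cokernel with kernel $B$. The resulting isomorphism is natural, because it is induced by the natural maps $z_i\sY\to\Tot\,\sY$.
\end{proof}

\subsection{A functorial change of marking}
We now raise the first marking from $B$ to $W$. The resulting diagrams need not be tight, so Proposition \ref{prop_lift} no longer makes their choice functorial. We use a Kan extension for this purpose.

\begin{prop}\label{prop_section}
There is an additive functor $\Lambda\colon\W\to\D(K)$, with admissible values, together with natural isomorphisms
\[
Q\Lambda(C,W)\cong(C,W,W)\qquad\text{and}\qquad H\,\Tot\,\Lambda(C,W)\cong hC.
\]
\end{prop}
\begin{proof}
Let $\overline K\subseteq K$ be the subposet formed by the $b_i$ and the $z_i$. Let $p\colon K\to\overline K$ be the retraction with $p(w_i)=b_i$, and consider the unit
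\[
\eta_{\sY}\colon\sY\to p^*p_!\sY.
\]
We claim that it is inverted by $\Tot$ and by all the functors $w_j$ and $c_j$. These functors are exact, so by \eqref{eq_pres} we may assume that $\sY=x_!M$. Then $p^*p_!\sY$ is constant with value $M$ on $\{y:p(y)\geq p(x)\}$ and vanishes elsewhere, and $\eta_\sY$ is invertible at each $y\geq x$.

If $x=b_i$ or $x=z_i$, the two sets coincide and $\eta_\sY$ is invertible. Let $x=w_i$. Then $p^*p_!\sY\cong(b_i)_!M$. The cone of $\eta_\sY$ is concentrated at $b_i$ and $z_{i+1}$, and the map between these two values is invertible. So this cone is killed by every $w_j$ and every $c_j$. Finally, for both $(w_i)_!M$ and $(b_i)_!M$, the natural map from the value at $w_i$ to the homotopy colimit is invertible. Hence $\Tot(\eta_\sY)$ is invertible, and the claim is proved.

Now let $\sY$ be admissible, with $Q\sY=(C,V,W)$. The maps $b_i\to w_i$ of $p^*p_!\sY$ are invertible, because $p(b_i)=p(w_i)$. By the claim, $p^*p_!\sY$ is admissible and $Q(\eta_\sY)$ identifies its marked object with $(C,W,W)$. In view of Lemma \ref{lem_tot}, we can take $\Lambda:=p^*p_!L$.
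\end{proof}

\section{The periodic realization functor}\label{sec_real}

In this section we define the realization functor and prove that it is exact. We keep the setting of Section \ref{sec_crowns}, and we identify $Q\Lambda(C,W)$ with $(C,W,W)$.

\begin{defn}
The {\bf periodic realization functor} is
\[
\real\colon\Dif(\F)\to\T,\qquad\real(C):=\Tot\,\Lambda(C,B(C)).
\]
\end{defn}

The diagram $\Lambda(C,B)$ is pulled back from a crown whose vertices realize $B$ and $Z$, so this is Franke's recipe. By Proposition \ref{prop_section} and the conservativity of $H$, the map $(C,B)\to(C,W)$ induces an isomorphism
\begin{equation}\label{eq_indep}
\real(C)\overset{\cong}\longrightarrow\Tot\,\Lambda(C,W).
\end{equation}
This isomorphism is natural in $(C,W)\in\W$, because $\Lambda$ is a functor.

\begin{thm}\label{thm_real}
The functor $\real$ is additive, and $H\circ\real\cong h$. For each short exact sequence $0\to C'\overset{f}\to C\overset{g}\to C''\to0$ of differential objects in $\F$, there is a triangle
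\[
\real(C')\xrightarrow{\real(f)}\real(C)\xrightarrow{\real(g)}\real(C'')\overset{\delta}\longrightarrow\Sigma\,\real(C'),
\]
where $\delta$ is natural in the sequence. Consequently, $\real$ induces an exact functor $\Kp(\F)\to\T$ that vanishes on acyclic objects.
\end{thm}
\begin{proof}
The first sentence follows from Proposition \ref{prop_section}. Regard $C'$ as a subobject of $C$, write $Z':=Z(C')$, $B:=B(C)$ and $B'':=B(C'')$, and put
\[
W:=Z'+B\subseteq Z(C).
\]
Since $B\cap C'\subseteq Z'$, we have $W\cap C'=Z'$. Since $g$ is an epimorphism, we have $g(W)=g(B)=B''$. Thus
\begin{equation}\label{eq_ses}
0\to(C',Z')\overset{f}\longrightarrow(C,W)\overset{g}\longrightarrow(C'',B'')\to0
\end{equation}
is a sequence in $\W$ that is exact in both entries. It depends functorially on the given sequence.

\smallskip\noindent$\bullet$ {\bf The triangle.}
Complete $\Lambda f$ to a triangle
\[
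\Lambda(C',Z')\overset{\Lambda f}\longrightarrow\Lambda(C,W)\overset{\gamma}\longrightarrow\sY\overset{+}\longrightarrow
\]
in $\D(K)$. Apply the exact functors $b_i$, $w_i$ and $c_i$, and then $H$. In each case $\Lambda f$ induces a monomorphism, so the long exact sequences break into short ones. By \eqref{eq_ses}, $\sY$ is admissible, and there is an isomorphism $Q\sY\cong(C'',B'',B'')$ under which $Q\gamma$ becomes $g$.

Both $\sY$ and $\Lambda(C'',B'')$ are tight. By Proposition \ref{prop_lift}, the isomorphism just found lifts to $\sY\cong\Lambda(C'',B'')$. Under it, $\gamma$ and $\Lambda g$ have the same image under $Q$. Their target is tight, so they are equal, again by Proposition \ref{prop_lift}. We obtain a triangle
\begin{equation}\label{eq_tri}
\Lambda(C',Z')\overset{\Lambda f}\longrightarrow\Lambda(C,W)\overset{\Lambda g}\longrightarrow\Lambda(C'',B'')\overset{\widetilde\delta}\longrightarrow\Sigma\Lambda(C',Z').
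\end{equation}

\noindent$\bullet$ {\bf Naturality.}
Let $(a',a,a'')$ be a morphism to a second short exact sequence, with maps $f_1$ and $g_1$. Choose any triangles \eqref{eq_tri} for the two sequences. The pair $(\Lambda a',\Lambda a)$ extends to a morphism of triangles, say with third component $\theta$. Then
\[
Q\theta\circ g=g_1a=a''g.
\]
Since $g$ is an epimorphism, $Q\theta=a''$. The target of $\theta$ is tight, so $\theta=\Lambda a''$. This proves that $\widetilde\delta$ is natural. Taking the identity morphism shows that it does not depend on any choice. The required triangle is obtained by applying $\Tot$ to \eqref{eq_tri} and using \eqref{eq_indep}.

\smallskip\noindent$\bullet$ {\bf Passage to the homotopy category.}
As $H$ is conservative, $\real$ kills acyclic objects. In particular it kills contractible ones, and so it factors through $\Kp(\F)$. The connecting maps of the sequences
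\begin{equation}\label{eq_shift}
0\to C'\to\mathrm{Cone}(\id_{C'})\to C'[1]\to0
\end{equation}
form a natural isomorphism $\sigma\colon\real(C'[1])\to\Sigma\,\real(C')$. Up to isomorphism, a triangle of $\Kp(\F)$ has the form $(f,g,k)$, where $(f,g)$ is a short exact sequence that splits in $\F$, and $k\colon C''\to C'[1]$ is the third component of a morphism from this sequence to \eqref{eq_shift} extending $\id_{C'}$. Naturality gives $\delta=\sigma\circ\real(k)$. So $(\real,\sigma)$ is an exact functor.
\end{proof}

\section{Conditions for $\real$ to be an equivalence}\label{sec_equiv}

In this section we verify (R.1) and (R.2) under Franke's hypotheses and conclude by d\'evissage. We then extend the result to diagrams and show that the dimension bound cannot be improved.

\medskip\noindent
{\bf Setting for Section \ref{sec_equiv}.}
We fix a conservative homology theory $H\colon\T\to\A$ and a splitting of $\A$ of order $N\geq2$.

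\subsection{Objects with homology in a single weight}
Suppose that projectives lift. If $X\in\T$ has projective homology, it receives a homology isomorphism from a lift of $HX$. So $X$ is itself such a lift, and $\T(X,-)\cong\A(HX,H-)$. The following consequence is standard (see \cite{Fr,Pa12}).

\begin{lem}\label{lem_moore}
Suppose that projectives lift. Let $\F=\F[1]$ be closed under subobjects and finite sums, contain the projectives, and consist of objects of projective dimension at most $N-2$. Then {\rm(R.1)} and {\rm(R.2)} hold.
\end{lem}
\begin{proof}
Let $X,Y\in\M_i$ and $m:=\pd HX$. If $m>0$, lift an epimorphism from a projective of $\A_i$ onto $HX$. This gives a triangle
\[
X'\to P\to X\to\Sigma X'
\]
with $P,X'\in\M_i$, with $HP$ projective, and with $\pd HX'=m-1$.

We first show that $\T(\Sigma^kX,Y)=0$ for $1\leq k\leq N-1-m$. If $m=0$, this group is $\A(HX[k],HY)$, which vanishes because $N$ does not divide $k$. If $m>0$, it lies in an exact sequence between $\T(\Sigma^{k+1}X',Y)$ and $\T(\Sigma^kP,Y)$, and both vanish by induction. Since $m\leq N-2$, we may take $k=1$. This is (R.2).

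Hence, for $m>0$, the sequence $0\to\T(X,Y)\to\T(P,Y)\to\T(X',Y)$ is exact. Comparing it with the analogous sequence in $\A$ shows, by induction on $m$, that $H$ is fully faithful on $\M_i$.

Finally, a non-projective $M\in\F\cap\A_i$ is the cokernel of a monomorphism $M'\to M_0$ in $\F\cap\A_i$, with $M_0$ projective and $\pd M'<\pd M$. By induction and fullness, this monomorphism is induced by a map in $\M_i$. The cone of that map has homology $M$.
\end{proof}

\subsection{The equivalence}

\begin{thm}\label{thm_main}
Suppose that projectives or injectives lift, and that $\A$ has global dimension $d<N$. Then there is an equivalence of triangulated categories $\real\colon\Dp(\A)\to\T$ with $H\circ\real\cong h$.
\end{thm}
\begin{proof}
Passing to the opposite derivator and to $\A^\op$ exchanges the two cases, and $\Dp(\A^\op)\cong\Dp(\A)^\op$. So we may assume that projectives lift.

Let $\F$ be any subcategory as in Lemma \ref{lem_moore}. The subobjects of projectives form one, since their projective dimension is at most $\max(d-1,0)\leq N-2$. By Theorem \ref{thm_real} and Lemma \ref{lem_res}, we obtain an exact functor
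\[
\real\colon\Dp(\A)\cong\Kp(\F)/\{\text{acyclic objects}\}\to\T
\]
with $H\circ\real\cong h$. We compute in the equivalent category $\Kp(\Pj)$.

Let $P$ be a projective object with zero differential, and let $C\in\Kp(\Pj)$. Consider the maps
\[
\Kp(\Pj)(P,C)\xrightarrow{\real}\T(\real\,P,\real\,C)\overset{H}\longrightarrow\A(P,hC).
\]
The composite is bijective because $P$ is projective. The second map is bijective because $\real\,P$ has projective homology. So the first map is bijective.

The objects $P$ generate $\Kp(\Pj)$ as a triangulated category. Indeed, if $hC$ is projective, then $C$ is isomorphic to $hC$ with zero differential. Otherwise, choose a map $P\to C$ that is an epimorphism in homology. The homology of its cone has smaller projective dimension, and we conclude by induction. By d\'evissage, $\real$ is fully faithful.

Its essential image is then a triangulated subcategory of $\T$. It contains every object with projective homology, since such an object is determined up to isomorphism by its homology. The same induction, now on $\pd HX$, shows that it contains every $X\in\T$.
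\end{proof}

For a finite poset $I$, let $\dim I$ be the largest $k$ such that $I$ contains a chain $x_0<\dots<x_k$.

\begin{cor}\label{cor_diagrams}
In the situation of Theorem \ref{thm_main}, suppose that $d\geq1$. For all finite posets $I$ with $\dim I<N-d$ there are equivalences of triangulated categories
\[
\real_I\colon\Dp(\A^I)\to\D(I).
\]
They commute, up to natural isomorphism, with restriction along maps between such posets.
\end{cor}
\begin{proof}
Again we may assume that projectives lift. The functor $H\circ\dia\colon\D(I)\to\A^I$ is a conservative homology theory on the base of $\D^I$. The projectives of $\A^I$ are the sums $\bigoplus_xx_!P_x$ with each $P_x$ projective, and they lift by the same formula. Each $M\in\A^I$ has a normalized bar resolution of length at most $\dim I$, whose $k$-th term is $\bigoplus_{x_0<\dots<x_k}(x_k)_!M_{x_0}$. Hence
\[
\pd M\leq\dim I+\max_x\pd M_x.
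\]
So $\A^I$ has global dimension less than $N$. If $\F\subseteq\A$ consists of the subobjects of projectives, then $\F^I$ satisfies the hypotheses of Lemma \ref{lem_moore}. Define $\real_I$ by the proof of Theorem \ref{thm_main}, using $\F^I$.

Restriction along $v\colon I\to J$ sends $\F^J$ to $\F^I$, preserves tight diagrams and commutes with $Q$. It therefore commutes with $L$. It also commutes with $p^*p_!$ and $\Tot$, since these act on the variable $K$ only. Thus $v^*\real_J\cong\real_I\,v^*$.
\end{proof}

\subsection{Optimality of the bound}

\begin{thm}\label{thm_sharp}
For each $N\geq2$ there are a strong stable derivator with base $\T$ and a conservative homology theory $H\colon\T\to\A$ such that projectives lift, $\A$ has a splitting of order $N$ and global dimension $N$, and $\T$ is not equivalent to $\Dp(\A)$.
\end{thm}
\begin{proof}
Fix a prime $\ell$. Let $\mathcal R$ be the Abelian category of cyclic diagrams
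\[
M_0\to M_1\to\dots\to M_{N-1}\to M_0
\]
of finite Abelian groups in which every full turn is multiplication by $\ell$, and the composite $M_{N-1}\to M_0\to M_1$ is zero. Then $\ell^2M_0=0$, and $\ell M_j=0$ for $j\neq0$. The category $\T:=\mathbf D^b(\mathcal R)$ is the base of the strong stable derivator $I\mapsto\mathbf D^b(\mathcal R^I)$, see \cite{Ke}.

The functor $M\mapsto M_0$ is represented by
\[
P_0=(\Z/\ell^2\twoheadrightarrow\Z/\ell=\dots=\Z/\ell\hookrightarrow\Z/\ell^2).
\]
For $j\neq0$, the functor $M\mapsto M_j$ is represented by the uniserial object $P_j$ with $\Z/\ell$ at the vertices $j,\dots,N-1,0$. The simple objects have minimal projective resolutions
\begin{gather*}
0\to P_{j+1}\to P_j\to S_j\to0\qquad(0\leq j\leq N-2),\\
0\to P_1\to P_0\to P_{N-1}\to S_{N-1}\to0.
\end{gather*}
Their Yoneda algebra thus has an $\mathbb F_\ell$-basis formed by the identities, one class $x_j\in\mathrm{Ext}^1(S_j,S_{j+1})$ for each $j\in\Z/N$, and the product $x_0x_{N-1}$.

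Let $G:=\bigoplus_{j=0}^{N-1}\Sigma^jS_j$, and let $R$ be its graded endomorphism ring. This is the same algebra, regraded so that $x_0,\dots,x_{N-2}$ have degree $0$ and $x_{N-1}$ has cohomological degree $N$. So the category $\A$ of finite graded $R$-modules has a splitting of order $N$.

The algebra $R$ is the path algebra of the cyclic quiver modulo all paths of length two, except the one with middle vertex $0$. For its simple representations $S'_j$, the syzygy of $S_j'$ is $S'_{j+1}$ when $j\leq N-2$, and the syzygy of $S'_{N-1}$ is the projective cover of $S'_0$. So $R$ has global dimension $N$.

The homology theory $H:=\bigoplus_n\T(G,\Sigma^n-)$ is conservative, since $G$ generates $\T$. The indecomposable projectives of $\A$ lift to the shifts of the $S_j$. Finally, $\ell$ annihilates every morphism of $\Dp(\A)$, whereas $\ell\cdot\id_{P_0}\neq0$ in $\T$. An equivalence between additive categories is additive, so none exists.
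\end{proof}

\section{Applications to exotic equivalences}

In this last section we apply Theorem \ref{thm_main} to the derivators of some stable $\infty$-categories. We begin with modules. For a graded ring $R_*$, let $\mathbf D(R_*)$ be its derived category as a dg ring with zero differential.

\begin{cor}\label{cor_modules}
Let $R$ be an $A_\infty$ ring spectrum. Suppose that $\pi_*R$ is concentrated in degrees divisible by $N\geq2$ and has graded right global dimension $d<N$. Then there is an equivalence of triangulated categories
\[
\mathbf D(\pi_*R)\cong\Ho(\Mod(R))
\]
that carries homology to homotopy groups. In particular, $\Ho(\Mod(R))$ is algebraic.
\end{cor}
\begin{proof}
Let $\A$ be the category of graded right $\pi_*R$-modules, split by the residue of the degree modulo $N$. Its differential objects are the dg modules. The homology theory $\pi_*$ is conservative, and projectives lift to retracts of sums of shifts of $R$.
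\end{proof}

The following examples all have $N-d\leq2$:
\[
\begin{array}{l|l|c|c}
R&\pi_*R&d&N\\ \hline
KU&\Z[u^{\pm1}],\ |u|=2&1&2\\
KU_{(2)}&\Z_{(2)}[u^{\pm1}],\ |u|=2&1&2\\
ko[1/2]&\Z[1/2][x],\ |x|=4&2&4\\
\mathit{tmf}[1/6]&\Z[1/6][c_4,c_6],\ |c_4|=8,\ |c_6|=12&3&4\\
BP\langle2\rangle\text{ at }p=3&\Z_{(3)}[v_1,v_2],\ |v_1|=4,\ |v_2|=16&3&4
\end{array}
\]

Kasparov's category of separable complex $C^*$-algebras is triangulated \cite{MN}, and it is the homotopy category of a stable $\infty$-category \cite{LN}. The {\bf bootstrap category} is its smallest triangulated subcategory that contains $\mathbb C$ and is closed under countable sums.

\begin{cor}\label{cor_boot}
The bootstrap category is triangle equivalent to the derived category of $2$-periodic complexes of countable Abelian groups, by an equivalence that carries $K$-theory to homology.
\end{cor}
\begin{proof}
Let $\A$ be the category of countable $\Z/2$-graded Abelian groups, so that $d=1$ and $N=2$. By the universal coefficient theorem \cite{RS}, the homology theory $K_*$ is conservative on the bootstrap category, and free groups lift to countable sums of copies of $\mathbb C$ and $C_0(\mathbb R)$.
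\end{proof}

Finally, let $E(n)$ be the Johnson--Wilson spectrum at a prime $p$, with $n\geq1$. Let $L_n\Sp$ be the $\infty$-category of $E(n)$-local spectra, and let $\A(n)$ be the category of $E(n)_*E(n)$-comodules. We use the following known facts (see \cite{Fr,Ps,PP}):
\begin{itemize}
\item $E(n)_*\colon\Ho(L_n\Sp)\to\A(n)$ is a conservative homology theory along which injectives lift;
\item $\A(n)$ has a splitting of order $2p-2$;
\item if $p>n+1$, then $\A(n)$ has global dimension $n^2+n$.
\end{itemize}
The category $\Ho(L_n\Sp)$ is called {\bf rigid} if every stable model category with a triangle equivalent homotopy category is Quillen equivalent to $E(n)$-local spectra.

\begin{cor}\label{cor_chromatic}
If $2p-2>n^2+n$, there is an equivalence of triangulated categories
\[
\Dp(\A(n))\cong\Ho(L_n\Sp),
\]
and $\Ho(L_n\Sp)$ is not rigid. In particular, the $K_{(p)}$-local stable homotopy category $\Ho(L_1\Sp)$ is rigid if and only if $p=2$.
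\end{cor}
\begin{proof}
The inequality implies $p>n+1$, so Theorem \ref{thm_main} gives the equivalence. The category $\Dp(\A(n))$ is the homotopy category of Franke's model category of differential comodules \cite{Fr}, whose mapping spectra are $H\Z$-modules and hence $K(1)$-acyclic. The endomorphism spectrum of the $E(n)$-local sphere is the $E(n)$-local sphere, which is not $K(1)$-acyclic. So the two models are not Quillen equivalent.

For $n=1$ the inequality holds at every odd prime. Rigidity at $p=2$ is Roitzheim's theorem \cite{Ro}.
\end{proof}

\begin{thebibliography}{BBD82}

\bibitem[BM08]{BM} H.-J. Baues and F. Muro, \emph{Cohomologically triangulated categories I}, J. K-Theory 1 (2008).

\bibitem[Be87]{Be} A. A. Beilinson, \emph{On the derived category of perverse sheaves}, in: $K$-theory, arithmetic and geometry, Lecture Notes in Math. 1289, Springer, 1987, 27--41.

\bibitem[BBD82]{BBD} A. A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

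\bibitem[Bo85]{Bo} A. K. Bousfield, \emph{On the homotopy theory of $K$-local spectra at an odd prime}, Amer. J. Math. 107 (1985).

\bibitem[Fr96]{Fr} J. Franke, \emph{Uniqueness theorems for certain triangulated categories possessing an Adams spectral sequence}, K-theory Preprint Archives 139 (1996).

\bibitem[Gr13]{Gr} M. Groth, \emph{Derivators, pointed derivators and stable derivators}, Algebr. Geom. Topol. 13 (2013).

\bibitem[He68]{He} A. Heller, \emph{Stable homotopy categories}, Bull. Amer. Math. Soc. 74 (1968).

\bibitem[Ke07]{Ke} B. Keller, \emph{Le d\'erivateur triangul\'e associ\'e \`a une cat\'egorie exacte}, in: Categories in algebra, geometry and mathematical physics, Contemp. Math. 431, Amer. Math. Soc., 2007.

\bibitem[LN18]{LN} M. Land and T. Nikolaus, \emph{On the relation between $K$- and $L$-theory of $C^*$-algebras}, Math. Ann. 371 (2018).

\bibitem[MN06]{MN} R. Meyer and R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006).

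\bibitem[Pa12]{Pa12} I. Patchkoria, \emph{On the algebraic classification of module spectra}, Algebr. Geom. Topol. 12 (2012).

\bibitem[Pa17a]{Pa17a} I. Patchkoria, \emph{The derived category of complex periodic $K$-theory localized at an odd prime}, Adv. Math. 309 (2017).

\bibitem[Pa17b]{Pa17b} I. Patchkoria, \emph{On exotic equivalences and a theorem of Franke}, Bull. Lond. Math. Soc. 49 (2017).

\bibitem[PP21]{PP} I. Patchkoria and P. Pstr\k{a}gowski, \emph{Adams spectral sequences and Franke's algebraicity conjecture}, arXiv:2110.03669.

\bibitem[Ps21]{Ps} P. Pstr\k{a}gowski, \emph{Chromatic homotopy theory is algebraic when $p>n^2+n+1$}, Adv. Math. 391 (2021).

\bibitem[Ro07]{Ro} C. Roitzheim, \emph{Rigidity and exotic models for the $K$-local stable homotopy category}, Geom. Topol. 11 (2007).

\bibitem[RS87]{RS} J. Rosenberg and C. Schochet, \emph{The K\"unneth theorem and the universal coefficient theorem for Kasparov's generalized $K$-functor}, Duke Math. J. 55 (1987).

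\bibitem[Vi18]{Vi} S. Virili, \emph{Morita theory for stable derivators}, arXiv preprint, July 2018.

\end{thebibliography}

\end{document}
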